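# Points of bounded height on degenerating families of unipotent orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Manin–Peyre conjecture, outside a thin set, for a class of varieties on which a unipotent group acts without an open orbit. The orbits may have any codimension, and their closures may vary in moduli, have arbitrary monodromy and break into components.

**Contents.** Introduction. 1. Geometry. 2. Heights, averaging formula. 3. Divisor sums on projective space. 4. Volumes. 5. Blow-ups.

## Introduction

Let $X$ be a smooth projective rational variety over $\mathbf Q$ with big anticanonical class, and let $H$ be the height attached to an adelic metric on $K_X^{-1}$. For $\mathcal R\subset X(\mathbf Q)$, let $N(\mathcal R,B)$ be the number of $x\in\mathcal R$ with $H(x)\le B$. The formula proposed by Manin and Peyre ([FMT], [P1], [P2]) is
$$N(\mathcal R,B)\sim\frac{\alpha(X)\,\tau(X(\mathbf A))}{(\rho-1)!}\,B(\log B)^{\rho-1},\tag{$*$}$$
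where $\mathcal R$ is the complement of a suitable thin set. Here $\rho=\operatorname{rk}\operatorname{Pic}X$, $\tau$ is the Tamagawa measure, and $\alpha(X)$ is the integral of $e^{\langle K_X,y\rangle}$ over the dual of the effective cone.

Harmonic analysis yields $(*)$ for flag varieties [FMT] and toric varieties [BT2]. Chambert-Loir and Tschinkel [CT1] turned to vector groups because their compactifications have moduli. They treated blow-ups of the plane in collinear points, and later all equivariant compactifications of vector groups [CT3]. Shalika and Tschinkel [ShT] treated two-sided compactifications of unipotent groups. All these varieties have an open orbit. The fibration theorems of [StT] and [CT2] concern locally trivial bundles.

Here we let the orbit closures move and degenerate, and we count points on the total space. Three difficulties appear. The main term comes from fibres whose own height is a power of $B$. The Picard rank of the fibres can jump on a dense set, as in the counterexample of Batyrev and Tschinkel [BT1]. Finally, reducible fibres increase $\rho$, and the corresponding logarithms come from correlations of divisor functions. For conic bundle surfaces, Frei, Loughran and Sofos [FLS] obtained lower bounds from such correlations. Browning and Heath-Brown [BH] proved an asymptotic formula outside a thin set for a particular quadric bundle.

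**Theorem 1.** *Let a unipotent group $G$ act on a smooth projective geometrically integral variety $X$ over $\mathbf Q$. Let $\pi:X\to\mathbf P^m$, $m\ge1$, be a flat $G$-invariant morphism of relative dimension $n\geq 1$. Assume:*

*(a) the geometric generic fibre contains a dense orbit;*

*(b) all geometric fibres are semi-log-canonical;*

*(c) over each point of codimension one the fibre has canonical singularities, except at the generic points of finitely many $\mathbf Q$-rational hyperplanes, where we only require its irreducible components to be geometrically irreducible.*

*Then $-K_X$ is big, and there is a set $\mathcal R\subset X(\mathbf Q)$ with thin complement for which $(*)$ holds, for every adelic metric. The points of $\mathcal R$ are equidistributed in $X(\mathbf A)$ with respect to $\tau$.*

The group need not be commutative, stabilizers are allowed, and nothing is assumed about the boundary of the general orbit. Normal crossing fibres satisfy (b). Here is a concrete case.

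**Corollary 2.** *Let $P\to\mathbf P^1$ be the projective completion of the vector bundle $\mathcal O(e)^{\oplus n}$. Let $X$ be the blow-up of $P$ along any $s$ disjoint smooth geometrically irreducible subvarieties of codimension at least two, contained in the union of $e$ rational fibres. Then $(*)$ holds on a dense open subset of $X$, with $\rho=s+2$.*

The proof does not estimate the number of points on any single fibre. In Section 2 we average the counting problem over $G(\mathbf A)/G(\mathbf Q)$ and show, by a disjointness argument, that nothing is lost. The average is a sum of adelic volumes, which we evaluate in Sections 3 and 4 with the inverse theorem of Green, Tao and Ziegler.

To allow arbitrary monodromy we use one result that is so far available only in preprints: a zero-free half-plane for Dedekind zeta functions (Theorem 4.1). It is not needed when the covers $C_\alpha$ of 1.1 are constant, as in Corollary 2.

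Implied constants may depend on $X$, $G$, $\pi$ and the metrics. The letters $C$ and $c$ denote large and small positive constants. We write $[h]$ for the Dirac mass at $h$ and $\|\cdot\|$ for the total variation of a measure.

## 1. Geometry

### 1.1. Generalities

The open orbit in the generic fibre is an affine space over $\mathbf Q(\mathbf P^m)$, since $G$ is unipotent. Let $L_1,\dots,L_k$ be primitive linear forms defining the hyperplanes in (c). Choose a primitive squarefree form $\Delta$, divisible by the $L_i$, with the following properties over $V=\{\Delta\ne0\}$.

- The morphism $\pi$ is smooth, and there is an open subset $X^\circ\simeq V\times\mathbf A^n$ whose fibres $O_t$ are orbits.
- The complement of $X^\circ$ is a union of prime divisors $D_1,\dots,D_b$, and is flat over $V$ with reduced fibres.
- The geometric components of the fibres of $D_\alpha$ are parametrized by an irreducible finite étale cover $C_\alpha\to V$.

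We shall enlarge $\Delta$ once more in 1.4. Let $k_\alpha$ be the field of constants of $C_\alpha$.

Let $\mathcal T$ be the set of $t\in V(\mathbf Q)$ for which each fibre $C_{\alpha,t}$ is the spectrum of a field $K_{\alpha,t}$. Its complement is thin, and contains $O(T^{m+1/2}\log T)$ points of height at most $T$ [Se]. We take
$$\mathcal R=\bigcup_{t\in\mathcal T}O_t(\mathbf Q).$$
The complement of $\mathcal R$ is thin, because the generic fibre of $\pi$ is geometrically integral.

Write $F=\pi^*\mathcal O(1)$ and $\pi^*\{L_i=0\}=E_{i0}+\dots+E_{ir_i}$, and put $r=\sum r_i$.

**Proposition 1.2.**

1. *The classes $F$, $D_\alpha$ and $E_{ij}$ $(j\ge1)$ form a basis of $\operatorname{Pic}X$. Thus $\rho=1+r+b$. The $L$-function of $\operatorname{Pic}X_{\overline{\mathbf Q}}$ is $\zeta^{1+r}\prod\zeta_{k_\alpha}$.*
2. *The effective cone is generated by $F$, the $D_\alpha$ and all the $E_{ij}$.*
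3. *The class $-K_X-(m+1)F-\sum D_\alpha$ is effective. Hence $-K_X$ is big, and*
$$-K_X=\kappa_0F+\sum_\alpha\kappa_\alpha D_\alpha+\sum_{i,\ j\ge1}\kappa_{ij}E_{ij},\qquad\kappa_\alpha\ge1.$$

*Proof.* The Picard group of the generic fibre is free on the $D_\alpha$. By flatness and (b), (c), every vertical prime divisor other than the $E_{ij}$ is a pull-back from $\mathbf P^m$. The same description holds over $\overline{\mathbf Q}$, which gives (1).

The group $G$ fixes a nonzero vector in every nonzero space of sections. So every effective divisor is equivalent to an invariant one, which gives (2).

For (3), take $n$ vector fields from $\operatorname{Lie}G$ which are generically independent. The fibres are reduced, so $\pi$ is smooth outside codimension two. The wedge product of these fields is therefore a section of $K_{X/\mathbf P^m}^{-1}$, and it vanishes on every $D_\alpha$. Finally, $(m+1)F+\sum D_\alpha$ is a combination of all the generators in (2) with positive coefficients. ∎

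### 1.3. Metrizations

We represent $t\in\mathbf P^m(\mathbf Q)$ by a primitive integer vector, with Euclidean norm $|t|$, and we give $\mathcal O(1)$ the corresponding metric. Let $\tau_v$ and $\tau_{\mathbf P,v}$ be the local Tamagawa measures of $X$ and $\mathbf P^m$. The induced metric on $K_{X/\mathbf P^m}$ defines measures $\mu_{t,v}$ on the smooth fibres, and
$$\tau_v=\int\mu_{t,v}\,d\tau_{\mathbf P,v}(t).$$

For a parameter $w$, put
$$S=\{\infty\}\cup\{p\le w\},\qquad\delta_w=\prod_{p\le w}(1-1/p).$$
A subscript $S$ denotes a product over $S$, and a superscript $S$ a product over the remaining places. By 1.2(1) and Mertens' theorem for the fields $k_\alpha$, every continuous $\phi$ depending on finitely many places satisfies
$$\int\phi\,d\tau=\lim_{w\to\infty}\delta_w^{\,\rho}\int\phi\,d\tau_S.\tag{1}$$

Choose logarithmic local heights $\lambda_{D,v}$ for our divisors, given by a model at almost all places. By changing $\lambda_{D_1,v}$ at finitely many places, we make the relation in 1.2(3) an isometry. Put
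$$h_v=\sum\kappa_\alpha\lambda_{D_\alpha,v}+\sum\kappa_{ij}\lambda_{E_{ij},v},\qquad\sigma_{t,v}=(h_v)_*\mu_{t,v}.$$

A *factorization* at $t\in V(\mathbf Q)$ is a family $\mathbf a=(a_{ij})$ of positive integers with $a_{i0}\cdots a_{ir_i}=|L_i(t)|$ for all $i$. The number of factorizations is
$$\Xi(t)=\prod_id_{r_i+1}(|L_i(t)|).$$
Set $\kappa(\mathbf a)=\sum_{j\ge1}\kappa_{ij}\log a_{ij}$. Let $\gamma_{t,p}=\sum[\kappa(\mathbf a)]$, summed over the factorizations of the $p$-parts of the $|L_i(t)|$. Finally put
$$\ell_p(t)=v_p(\Delta(t)),\qquad\ell_\infty(t)=\log^+\bigl(|t|^{\deg\Delta}/|\Delta(t)|\bigr).$$

**Proposition 1.4.** *After enlarging $\Delta$, there are a finite set of places $S_0\ni\infty$ and a closed subset $Y\subset\{\Delta=0\}$, of codimension at least two in $\mathbf P^m$, with the following properties. Call $p$ exceptional for $t\in V(\mathbf Q)$ if $t\bmod p$ lies in $Y$, or if $p^2$ divides some $L_i(t)$.*

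1. *For every place $v$, we have $\|\sigma_{t,v}\|\le C(1+\ell_v(t))^C$.*
2. *If $p\notin S_0$ and $p\nmid\Delta(t)$, then*
$$\Bigl\|\sigma_{t,p}-[0]-p^{-1}\sum_\alpha\#C_{\alpha,t}(\mathbf F_p)\,[\kappa_\alpha\log p]\Bigr\|\le Cp^{-3/2}.$$
3. *If $p\notin S_0$ divides $\Delta(t)$ and is not exceptional, then $\|\sigma_{t,p}-\gamma_{t,p}\|\le Cp^{-1/2}$.*

For related estimates on fibres with mild singularities, see [CGH].

*Proof.* (1) By weak toroidalization [ADK], there are smooth projective modifications $X'\to X$ and $P'\to\mathbf P^m$, with strict normal crossing divisors $D'$ and $B'$, such that $\pi$ lifts to a log smooth morphism $\pi':(X',D')\to(P',B')$. We may assume that $D'$ contains the preimage of $X\setminus X^\circ$. Omitting pull-backs from the notation, write
$$K_{X'}+D'-(K_{P'}+B')=K_{X/\mathbf P^m}+\sum_Ec_EE.$$

The morphism $X\times_{\mathbf P^m}P'\to P'$ is flat and Gorenstein, with semi-log-canonical fibres. Its source, paired with the pull-back of $B'$, is log canonical by inversion of adjunction [Ko, Theorem 4.54]. Hence $c_E\ge0$ for $E\subset D'$. Smoothness of $\pi$ on $X^\circ$ gives $c_E\ge0$ for the other $E$. Smoothness of the generic fibre gives $c_E\ge1$ for horizontal $E\subset D'$.

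Now shrink $V$ so that it embeds in $P'\setminus B'$ and $X'_t\to X_t$ is birational for $t\in V$. Partition $X'_t(\mathbf Q_p)$ according to the intersection multiplicities $j_E$ with the components of $D'$.

Each piece has measure $O(1)$ for the relative logarithmic volume form, since $\pi'$ is a submersion in logarithmic coordinates. This bound is uniform in $p$. Indeed, at a prime of good reduction, the residues of the points, together with the leading coefficients of the equations of $D'$, lie on an $n$-dimensional variety of bounded complexity over $\mathbf F_p$. Each point of that variety accounts for measure $p^{-n}$.

So the piece has $\mu_{t,p}$-measure $O(p^{-\sum c_Ej_E})$. The vertical $j_E$ are $O(1+\ell_p(t))$, and the sum over the horizontal $j_E$ converges. At infinity the same argument applies to dyadic pieces.

(2) Each residue disc has measure $p^{-n}$, and $\#O_t(\mathbf F_p)=p^n$. Apply the Lang–Weil estimate to the $D_{\alpha,t}$. The points meeting the boundary with total multiplicity at least two have measure $O(p^{-2})$.

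(3) We take $Y$ so large that the properties used below, which hold at the generic points of $\Delta=0$, hold outside $Y$. By Lang–Weil, the points with smooth reduction contribute $\gamma_{t,p}+O(p^{-1/2})$. It remains to consider points which reduce to a critical point of $\pi$.

Over a component with canonical generic fibre, the pair formed by $X$ and the pull-back of that component is purely log terminal. So $c_E\ge1$ for every $E\subset D'$ there, except the strict transform of the pull-back. The points in question either meet such an $E$, or reduce to a proper closed subset of the fibre of the strict transform. Their measure is $O(1/p)$.

Over $L_i=0$, stratify the critical locus by smooth varieties. Outside $\pi^{-1}(Y)$ each stratum is smooth over this hyperplane. The image of $d\pi$ along the stratum is then exactly the tangent space of the hyperplane, so $L_i\circ\pi$ vanishes there to order two. A point reducing to the stratum therefore satisfies $p^2\mid L_i(t)$, which is excluded. ∎

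## 2. Heights, averaging formula

### 2.1. Heights on adelic orbits

For $t\in V(\mathbf Q)$, let $\omega_t$ be a nowhere vanishing $n$-form on $O_t$. It is $G$-invariant, and $|\omega_t|$ is the Tamagawa measure on $O_t(\mathbf A)$. Extend the height to $O_t(\mathbf A)$ by
$$H(x)=|t|^{m+1}\prod_v\|\omega_t(x_v)\|_v=|t|^{\kappa_0}\exp\sum_vh_v(x_v).$$
By 1.2 we have $H(x)\gg|t|^{m+1}$, and by definition
$$|\omega_t|=H(x)\,|t|^{-m-1}\prod_v\mu_{t,v}.\tag{2}$$

For $g\in G(\mathbf A)$ and $x\in X(\mathbf A)$, let $e^{c(g,x)}$ be the product over $v$ of the norms of the maps $K_{X,x_v}\to K_{X,g_vx_v}$ induced by $g_v$. The cocycle $c$ is continuous, since $G(\mathbf Z_p)$ acts isometrically for almost all $p$. On $O_t(\mathbf A)$ we have $H(gx)=e^{c(g,x)}H(x)$.

Let $G(\mathbf A)$ act on $\mathcal Y=X(\mathbf A)\times\mathbf R$ by $g(x,h)=(gx,h+c(g,x))$. This action preserves
$$\tilde\tau=\frac{\alpha(X)}{(\rho-1)!}\ \tau\otimes e^h\,dh.$$
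Consider the map $x\mapsto(x,\log(H(x)/B))$. Let $\mathfrak n_B$ be the image under this map of the counting measure on $\mathcal R$, and $\mathfrak v_B$ the image of $\sum_{t\in\mathcal T}|\omega_t|$, both divided by $B(\log B)^{\rho-1}$.

**Theorem 2.2.** *The measures $\mathfrak v_B$ converge vaguely to $\tilde\tau$.*

This is proved in Section 4. We first deduce Theorem 1 from it.

### 2.3. From volumes to points

Unipotent groups have trivial Galois cohomology and Tamagawa number one. Unfolding therefore gives
$$\int_{G(\mathbf A)/G(\mathbf Q)}g_*\mathfrak n_B\,dg=\mathfrak v_B,$$
as in the counting method of Eskin and McMullen [EM].

The quotient has a relatively compact fundamental domain $\mathcal F$, so $\mathfrak n_B(\mathcal K)\le\mathfrak v_B(\overline{\mathcal F}\mathcal K)$ for compact $\mathcal K\subset\mathcal Y$. Thus the $\mathfrak n_B$ are locally bounded, and every limit point satisfies the hypothesis of the next proposition. It follows that $\mathfrak n_B\to\tilde\tau$. Summing over dyadic ranges of the height gives Theorem 1.

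**Proposition 2.4.** *Let $\mathfrak n$ be a $G(\mathbf Q)$-invariant Radon measure on $\mathcal Y$ such that $\int_{G(\mathbf A)/G(\mathbf Q)}g_*\mathfrak n\,dg=\tilde\tau$. Then $\mathfrak n=\tilde\tau$.*

This is a disjointness statement in the sense of Furstenberg [Fu]. The use of a random prime follows the Turán–Kubilius method.

*Proof.* Write $[G]=G(\mathbf A)/G(\mathbf Q)$. The measure $\int g_*\mathfrak n\otimes[g]\,dg$ on $\mathcal Y\times[G]$ is $G(\mathbf A)$-invariant and projects to $\tilde\tau$. Disintegrate it into probability measures $J_y$ on $[G]$. We may assume that $J_{gy}=g_*J_y$ for all $g$ and all $y$ in an invariant conull set [Zi, Proposition B.5]. It suffices to show that almost every $J_y$ is the Haar measure.

We prove this for the image of $J_y$ in $[\bar G]$, for each quotient $\bar G$ of $G$, by induction on $\dim\bar G$. Let $Z$ be the centre of $\bar G$. It is enough to test against continuous functions transforming under a character $\xi$ of $[Z]$. If $\xi$ is trivial or $\dim Z\ge2$, these functions come from a smaller quotient. So suppose that $\dim Z=1$ and $\xi\ne1$.

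For such a function $\varphi$, induction gives $\int|\varphi|\,dJ_y=\|\varphi\|_1\le\|\varphi\|_2$. Thus $J_y$ is represented on these functions by a vector $v(y)$ of norm at most one in the $\xi$-part of $L^2([\bar G])$, and $v(gy)=g\cdot v(y)$. Suppose for a contradiction that $\|v(y)\|\ge c_0>0$ on a set of positive measure in $X(\mathbf A)\times I$, where $I$ is a compact interval.

Let $\psi=\prod\psi_v$ be the standard character of $\mathbf A/\mathbf Q$. Choose a nonzero homomorphism $l:\bar G\to\mathbf G_a$, with $\xi=\psi\circ l$ if $\bar G=Z$.

*Claim. For every $\varepsilon>0$ there are $y$ with $\|v(y)\|\ge c_0$, an arbitrarily large prime $p$, and $g\in G(\mathbf Q_p)$, such that $\operatorname{Re}\psi_p(l(g))\le1/2$, and such that $g$ and all elements of $G(\mathbf Z_p)$ move $v(y)$ by at most $\varepsilon$.*

For each $y$, the condition on $G(\mathbf Z_p)$ holds for all large $p$, by continuity of the representation. If $l$ is nontrivial on the generic stabilizer, we take $g$ in the stabilizer of $x_p$, and then $gy=y$.

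Otherwise there is a regular function $f$ on the generic orbit with $f(gx)=f(x)+l(g)$. It is not constant, so it has a pole of some order $j\ge1$ along some $D_\alpha$. Choose a dense open subset of $D_\alpha$ which is smooth over $V$ and avoids the other components of the boundary and of $\operatorname{div}f$. Let $\mathcal C_p\subset X(\mathbf Z_p)$ be the set of points meeting it with multiplicity exactly one. For large $p$ split in $k_\alpha$, this set has probability $\pi_p\asymp1/p$ for the normalized measure $\tau_p$.

In each residue disc of a fibre we have $f=u/z^j$, where $u$ is a unit and $z$ is a coordinate. On $\mathcal C_p$ we have $z\in p\mathbf Z_p^\times$. So the mean of $\psi_p(f)$ on any nonempty fibre of $\mathcal C_p$ is $-1/(p-1)$ if $j=1$, and $0$ if $j\ge2$.

Take a finite set of such primes, with its minimum and $\sum\pi_p$ tending to infinity. Make three random choices:

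- choose $p$ with probability proportional to $\pi_p$;
- choose $y=(x,h)\in X(\mathbf A)\times I$ according to $\tilde\tau$, conditioned on $x_p\in\mathcal C_p$;
- obtain $y'$ from $y$ by choosing $x_p$ afresh in the same fibre of $\mathcal C_p$, according to $\mu_{t,p}$.

Both $y$ and $y'$ have density $\sum_p1_{\mathcal C_p}/\sum_p\pi_p$ with respect to the normalized measure $\tilde\tau$. By independence of the places, this density tends to $1$ in $L^2$. The points $y$ and $y'$ differ only at a large prime, so their distance tends to zero. By Lusin's theorem, $v(y')-v(y)\to0$ in probability.

There is $g\in G(\mathbf Q_p)$ with $gx_p=x'_p$. Since $h_p$ is constant on $\mathcal C_p$, we have $gy=y'$. Given $y$, the expectation of $\psi_p(l(g))$ is $O(1/p)$. So its real part is at most $1/2$ with conditional probability at least $1/4$. This proves the claim.

If $\bar G=Z$, then $g$ acts by the scalar $\psi_p(l(g))^{\pm1}$, and the claim gives $c_0\le\varepsilon$.

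If $\bar G\ne Z$, then $Z$ lies in the derived group, so the image of $g$ is not in $\bar G(\mathbf Z_p)Z(\mathbf Q_p)$. Let $Z=Z_1\subset Z_2\subset\cdots$ be the upper central series. After multiplying by an integral element, we may assume that $g$ lies in $Z_i(\mathbf Q_p)$ and is not integral modulo $Z_{i-1}$, for some $i\ge2$. The commutator pairings
$$Z_i/Z_{i-1}\times\bar G^{\rm ab}\to Z_{i-1}/Z_{i-2}$$
are bilinear and nondegenerate on the left, also modulo large primes. Taking $i-1$ successive commutators with integral elements, we therefore obtain every element of $p^{-1}\mathbf Z_p\subset Z(\mathbf Q_p)$. These are words of bounded length, so they move $v(y)$ by $O(\varepsilon)$. One of them satisfies $\operatorname{Re}\xi\le0$, which gives $c_0\ll\varepsilon$.

In both cases we have a contradiction. ∎

## 3. Divisor sums on projective space

### 3.1. Upper bounds

Since $\Delta$ is primitive and squarefree, the subset $\ell_p\ge j$ of $\mathbf Z_p^{m+1}$ has measure $O(p^{-\min(j,2)})$, and also $O(p^{-cj})$. The following lemma uses the method of Erdős [Er].

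**Lemma 3.2.** *Let $\xi_p$ be functions on $\mathbf Z_p^{m+1}$ with $1\le\xi_p\le(1+\ell_p)^A$, such that on $\{\ell_p=j\}$ the function $\xi_p$ depends only on $t\bmod p^{j+1}$. Let $t$ run over a residue class modulo $q\le T^{1/8}$, in a cube of side at least $T^{1/2}$ contained in $|t|\le AT$, omitting the zeros of $\Delta$. Then the mean of $\prod_{p\nmid q}\xi_p(t)$ is*
$$\ll_A\prod_{p\le T,\ p\nmid q}\int\xi_p.$$
*Fix $0<\beta\le1/20$. If we keep only those $t$ for which the primes $p\le T^\eta$, $p\nmid q$, contribute more than $T^\beta$ to $\Delta(t)$, this bound improves by a factor $O_\beta(e^{-\beta/\eta})+o(1)$.*

*Proof.* Put $z=T^\beta$. The product is always $T^{o(1)}$. Fix a small $c_1>0$. We may discard those $t$ for which $p^j\mid\Delta(t)$ for some $p\nmid q$ with $p\le z^{1/2}$, $j\ge2$ and $p^j>z^{c_1}$, since their density is bounded by a negative power of $T$.

Write the part of $|\Delta(t)|$ prime to $q$ as a product of prime powers, in increasing order of the primes. Let $d$ be the longest initial product which is at most $z$, and let $p_1$ be the next prime, or $\infty$ if there is none. There are two cases:

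- $p_1>z^{1/2}$;
- $d>z^{1/2}$ and $z^{1/(u+1)}<p_1\le z^{1/u}$ for an integer $u\ge2$.

In the second case $p_1$ exceeds any prescribed constant, provided $c_1$ is small enough.

Suppose that $d$ is $y$-smooth, with $y\le z$, and let $0\le\theta\le c/2$ with $y^\theta\le e^M$. Then
$$d^\theta\prod_{p\mid d}\xi_p\le\sum_a\ \prod_{p^j\|a}1_{\ell_p=j}\,(p^{j\theta}\xi_p-1),$$
where $a\le z$ runs over the $y$-smooth integers prime to $q$. Each term is nonnegative and periodic modulo $a^2$. So the mean of the right side is
$$\ll\prod_{p\le y,\ p\nmid q}\int p^{\theta\ell_p}\xi_p\ \ll_M\prod_{p\le y,\ p\nmid q}\int\xi_p.$$

In the first case the primes not dividing $d$ contribute a bounded factor, and we take $\theta=0$, $y=z$. In the second case they contribute at most $C^u$. We then take $y=z^{1/u}$ and $\theta=M/\log y$, so that $d^\theta\ge e^{Mu/2}$. For a large constant $M$, the contribution of $u$ is $O(e^{-u})$ times the stated bound.

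For the last assertion, note that $p_1\le T^\eta$ forces $u\ge\beta/\eta-1$. ∎

### 3.3. Correlations

Write $\sum'_{\mathbf a}$ for the sum over the factorizations of the parts of the $|L_i(t)|$ prime to $S$. Put $\mathcal L=\log B$ and
$$\Lambda=\Bigl\{(\theta,(u_{ij})_{j\ge1})\in\mathbf R_+^{1+r}:\ \sum_ju_{ij}\le\theta\text{ for all }i\Bigr\}.$$

**Proposition 3.4.** *Fix nonnegative continuous functions with compact support, $\varphi_\infty$ on $V(\mathbf R)$ and $\chi$ on $\mathbf R_{>0}\times\mathbf R^r$. Let $\varphi=\varphi_\infty\varphi_f$, where $\varphi_f\ge0$ is continuous with compact support in $\prod_{p\le w}V(\mathbf Q_p)$. Then*
$$\frac1{\mathcal L^{1+r}}\sum_{t\in\mathcal T}\frac{\varphi(t)}{|t|^{m+1}}{\sum_{\mathbf a}}'\chi\Bigl(\frac{\log|t|}{\mathcal L},\frac{\log a_{ij}}{\mathcal L}\Bigr)=\delta_w^{1+r}\int\varphi\,d\tau_{\mathbf P,S}\ \Bigl(\int_\Lambda\chi+\mathcal E\Bigr),$$
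*where $\limsup_{B\to\infty}|\mathcal E|$ tends to zero as $w\to\infty$, uniformly in $\varphi_f$.*

Correlations of divisor functions along linear forms were evaluated by Matthiesen [M1], [M2]. We need the sizes of the divisors as well, so we give the transference argument.

*Proof.* By approximation and partial summation, it suffices to study integer vectors $t\in T\mathcal Q$ in a residue class $t_0\bmod q$. Here $\mathcal Q$ is a fixed closed cube on which $\Delta\neq 0$, the modulus $q$ is composed of the primes $p\le w$, and $v_p(L_i(t_0))<v_p(q)$ for all these primes.

We may drop the condition $t\in\mathcal T$, by the bound for thin sets. We may also drop primitivity: by Lemma 3.2 applied to $t/d$, the vectors with a common factor $d>w$ give a relative error $O(\sum_{d>w}d^{-3/2})+o(1)$. The vectors that remain, taken up to sign and weighted by $|t|^{-m-1}$, have density $\delta_w\,d\tau_{\mathbf P,S}\,d\log|t|$.

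Write $t=t_0+qu$ and $N=T/q$, and ignore the $i$ with $r_i=0$. After changing signs, the part of $|L_i(t)|$ prime to $S$ is $W_iL_i(u)+b_i$. The prime factors of $W_i$ are exactly the $p\le w$, and $(b_i,W_i)=1$. The value $L_i(u)$ ranges over an interval $I_i$ whose length and endpoints are $\asymp N$.

For continuous functions $\chi_i$ with values in $[0,1]$, define on $I_i$
$$F_i(y)=(\delta_w\log T)^{-r_i}\sum_{a_0\cdots a_{r_i}=W_iy+b_i}\chi_i\Bigl(\frac{\log a_1}{\log T},\dots,\frac{\log a_{r_i}}{\log T}\Bigr).$$
Let $M_i$ be the integral of $\chi_i$ over the standard simplex. We must prove that
$$\mathbf E_u\prod_iF_i(L_i(u))\longrightarrow\prod_iM_i\tag{3}$$
along every sequence in which $w\to\infty$ and $T$ grows sufficiently fast in terms of $q$.

*Step 1. For polynomial nilsequences $\Theta$ of bounded complexity, $\mathbf E_{y\in I_i}(F_i(y)-M_i)\Theta(y)\to0$ uniformly.*

We omit the index $i$. By the factorization theorem [GT2, Theorem 1.19], after passing to a subsequence we may split $I$ into boundedly many progressions and approximate $\Theta$ on each by a Lipschitz function of a totally equidistributed polynomial orbit $g(y)\Gamma$. Passing to such a progression only multiplies $W$ by a bounded integer.

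Cut the sum over the $a_j$ into residue classes modulo $W$ and boxes $A_j\le a_j<(1+\varepsilon)A_j$. Counting integers in progressions shows that $F$ has mean $M+o(1)$. It also shows that the terms with some $a_j<T^\varepsilon$, and the boxes crossing an endpoint of $I$, contribute $O(\varepsilon)$.

On one of the other boxes, write $a_j=Wx_j+s_j$ and
$$P(x)=\Bigl(\prod_j(Wx_j+s_j)-b\Bigr)\big/W.$$
It suffices to show that $g(P(x))\Gamma$ is equidistributed on the box. Suppose not. The multiparameter Leibman theorem ([GT2, Theorem 8.6] and its erratum; all sides tend to infinity) gives a fixed nontrivial horizontal character with the following property. If $\vartheta(y)=\sum\vartheta_ly^l$ is its composite with $g$, then each nonconstant monomial $\prod x_j^{e_j}$ has a coefficient in $\vartheta\circ P$ within
$$O_\varepsilon\Bigl(\prod_j(A_j/W)^{-e_j}\Bigr)\tag{4}$$
of an integer.

Consider the monomials $(\prod x_j)^l$ in decreasing order of $l$. We find $\vartheta=\vartheta_0+\vartheta'+\vartheta''$, where $\vartheta'$ has rational coefficients with denominators $O_q(1)$, and $\vartheta''_l=O_q(N^{-l})$. Since $T$ is large in terms of $q$, the nonconstant coefficients of $\vartheta'\circ P$ are integers, and those of $\vartheta''\circ P$ are bounded by (4).

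The polynomial $P$ takes every value modulo every integer: choose $a_1,a_2,\dots$ prime to the modulus and vary $x_0$. So $\vartheta'$ is constant modulo one on $\mathbf Z$. By (4), $\vartheta''$ has bounded oscillation on the image of the real box, which is an interval of length $\gg N$. This contradicts total equidistribution.

*Step 2. A majorant.* Put $z=T^\beta$ and
$$\nu_i(y)=\frac{r_i!}{(\delta_w\log z)^{r_i}}\sum_{a\mid W_iy+b_i,\ a\le z}d_{r_i}(a).$$
Compose boundedly many of these functions with affine forms whose linear parts are bounded and pairwise non-proportional. If $\beta$ is small enough, their product has mean $1+o(1)$ on boxes of side $\asymp N$.

Indeed, on expanding, the pairwise coprime tuples of divisors give $1+o(1)$. A prime $p>w$ dividing two of the divisors imposes two independent conditions, so the other tuples give $O(\sum_{p>w}p^{-2})$. Thus the average $\nu$ of $1$ and the $\nu_i$ satisfies the linear forms condition of [GT1] on a cyclic group of prime order $\asymp N$. Wrap-around is handled by subdivision into boxes, as in [GT1, Appendix D].

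Let $F'_i$ be the restriction of $F_i$ to those $y$ for which the $T^\eta$-smooth part of $W_iy+b_i$ is at most $z$. Then $F'_i\ll_\eta\nu$. By Lemma 3.2, replacing $F_i$ by $F'_i$ changes both the left side of (3) and the mean of $F_i$ by $O(e^{-\beta/\eta})+o(1)$. For the mean of $F_i$, apply the lemma to the single form $L_i$ on a larger cube.

*Step 3. Transference.* We use the Hahn–Banach argument of [Go]. Let $\Theta$ range over the symmetric convex hull of the real nilsequences of a given complexity. By the minimax theorem,
$$\min_{0\le G_i\le M_i}\sup_\Theta\mathbf E(F'_i-G_i)\Theta=\sup_\Theta\mathbf E(F'_i\Theta-M_i\Theta_+)\le\sup_\Theta\mathbf E(F_i-M_i)\Theta_+.$$
The right side tends to zero by Step 1, since $\Theta_+$ is uniformly approximated by polynomials in $\Theta$. Letting the complexity grow slowly, we obtain functions $0\le G_i\le M_i$ on $I_i$ such that $F'_i-G_i$ is asymptotically orthogonal to all nilsequences of bounded complexity.

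We now use two results on functions bounded by a multiple of a majorant satisfying the linear forms condition. First, such a function has Gowers norm $o(1)$ if it is asymptotically orthogonal to nilsequences. This is the inverse theorem [GTZ], in the relative form of [DK]. Second, a function with Gowers norm $o(1)$, of sufficiently high order, contributes $o(1)$ to averages along pairwise non-proportional linear forms. This is [GT1, Proposition 7.1], whose proof uses only the linear forms condition.

So we may replace $F'_i$ by $G_i$ in (3). Since $0\le G_i\le M_i$ and $\mathbf E(M_i-G_i)\ll e^{-\beta/\eta}+o(1)$, letting $\eta\to0$ proves (3). ∎

## 4. Volumes

**Theorem 4.1** (Liu [Li]). *The Dedekind zeta function of every number field has no zero with $\operatorname{Re}s>7/8$.*

This builds on the corresponding theorem for Dirichlet $L$-functions [Op]. Cureton and Thorner had earlier obtained $31/32$ for all number fields (see [Li]). Any fixed half-plane would serve us.

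Let $K$ have bounded degree and absolute discriminant $D$, and let $R(a)$ be its number of ideals of norm $a$. The explicit formula gives
$$\sum_{p\le x}(R(p)-1)\ll x^{7/8}\log^2(Dx).\tag{5}$$
Littlewood's argument bounds $\zeta_K(s)$ by $O_\varepsilon((D|s|)^\varepsilon)$ for $\operatorname{Re}s\ge9/10$, away from the pole. Hence
$$\sum_{a\le x}R(a)=x\operatorname{Res}_{s=1}\zeta_K+O_\varepsilon(D^\varepsilon x^{19/20}).\tag{6}$$
We also use the elementary bound for nonnegative multiplicative functions,
$$\sum_{a\le x}R(a)\ll x\exp\sum_{p\le x}\frac{R(p)-1}p.\tag{7}$$

### 4.2. Euler products

Let $t\in\mathcal T$, and write $R_{\alpha,t}$ for the function $R$ of $K_{\alpha,t}$. This field is unramified outside $S_0$ and the primes dividing $\Delta(t)$, so its discriminant is $O(|t|^C)$. Let $x(t)\ge3$ be the least integer such that
$$\Bigl|\sum_{p\le x}(R_{\alpha,t}(p)-1)\Bigr|\le\frac x{\log^2x}\tag{8}$$
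for all $\alpha$ and all integers $x\ge x(t)$. By (5), $x(t)\ll(\log3|t|)^{20}$.

Let $\zeta_{t,p}$ be the measure on $\mathbf R_+$ with Laplace transform $\prod_\alpha\zeta_{K_{\alpha,t},p}(1+\kappa_\alpha s)$. Define a signed measure $\sigma'_{t,p}$ by
$$\sigma_{t,p}=\zeta_{t,p}*\sigma'_{t,p}.$$
Proposition 1.4 gives $\|\sigma'_{t,p}-\gamma_{t,p}\|\le\epsilon_p(t)$, where
$$\epsilon_p(t)=\begin{cases}C(1+\ell_p(t))^C&\text{if }p\in S_0\text{ or }p\text{ is exceptional},\\ Cp^{-1/2}&\text{for the other }p\mid\Delta(t),\\ Cp^{-3/2}&\text{for the remaining }p.\end{cases}$$
For a sufficiently large $C$, put
$$\Psi(t)=(1+\ell_\infty(t))^C(\log x(t))^C\prod_p(1+\epsilon_p(t)).$$
Let $\mathbf P_T$ be the measure which gives mass $\Xi(t)T^{-m-1}(\log T)^{-r}$ to each $t\in\mathcal T$ with $T/2<|t|\le T$.

**Lemma 4.3.** *The integrals of $\Psi^2$ and of each $\ell_v$ against $\mathbf P_T$ are bounded. Moreover, for every $\varepsilon>0$,*
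$$\lim_{w\to\infty}\limsup_{T\to\infty}\ \mathbf P_T\Bigl(x(t)>w\ \text{ or }\ \sum_{p>w}\epsilon_p(t)>\varepsilon\Bigr)=0.$$

*Proof.* The $p$-part of $\Xi$ has integral $1+r/p+O(p^{-2})$. Multiplying it by a fixed power of $1+\epsilon_p1_{\ell_p>0}$ changes this by $O(p^{-3/2})$. So Lemma 3.2 bounds all moments of $\prod(1+\epsilon_p)$, and likewise of any one $\ell_p$. For $\ell_\infty$, apply the lemma to cubes of side $T^{1/2}$. A proportion $O(e^{-cj}+T^{-c})$ of them meets $\ell_\infty\ge j$, and $\ell_\infty\ll\log T$ always.

Lemma 3.2 and Hölder's inequality give two further estimates. For any set $\mathcal B$,
$$\mathbf P_T(\mathcal B)\ll(\#\mathcal B/T^{m+1})^{1/2}(\log T)^C.\tag{9}$$
If $\mathcal B$ is a union of classes modulo $q\le T^{1/8}$, of density $d$, then
$$\mathbf P_T(\mathcal B)\ll d^{2/3}\prod_{p\mid q}(1+1/p)^C.\tag{10}$$
For (10), use the part of $\Xi$ prime to $q$ as the weight in Hölder's inequality.

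Consider the failure of (8) at a given $x\ll(\log T)^{20}$. For $p\notin S_0$, the value $R_{\alpha,t}(p)$ is a function of $t\bmod p$, up to an error $O(1_{p\mid\Delta(t)})$. By Lang–Weil, its mean is the number of ideals of norm $p$ in $k_\alpha$, plus $O(p^{-1/2})$.

By the prime ideal theorem for $k_\alpha$, a failure at a large $x$ thus forces a sum of independent bounded variables, indexed by the $p\le x$, to deviate from its mean by $\gg x/\log^2x$. Taking moments, this event has density $O_A(x^{-A})$ for every $A$, both modulo $\prod_{p\le x}p$ and in $|t|\le T$. Use (10) for $x\le\sqrt{\log T}$ and (9) otherwise. We obtain
$$\mathbf P_T(x(t)>x)\ll x^{-2}.$$
This completes the bound for $\Psi^2$, and also deals with the condition $x(t)>w$.

Put $M=(\log T)^A$ with $A$ large. By (10), the $t$ with an exceptional prime in $(w,M]$ have mass $O(\sum_{p>w}p^{-4/3})$. The proportion of $t$ with an exceptional prime above $M$ is $O(1/M+T^{-1/2})$. This is Ekedahl's sieve [Bh, Theorem 3.3] for $Y$, and a direct count for $p^2\mid L_i(t)$. Their mass tends to zero by (9).

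Finally, consider the sum of $p^{-1/2}$ over the $p>w$ dividing $\Delta(t)$. The primes above $M$ contribute $o(1)$. The others contribute $O(\sum_{p>w}p^{-7/6})$ in mean, by (10). ∎

### 4.4. Proof of Theorem 2.2

It suffices to use test functions $\phi(x)e^{-h}\Omega(h)$. Here $\phi=\prod\phi_v$ is continuous, with $0\le\phi_v\le1$ and $\phi_v=1$ for almost all $v$, and $\Omega\ge0$ is smooth with compact support and integral one. By (2), the integral of this function against $\mathfrak v_B$ is
$$\mathcal L^{1-\rho}\sum_{t\in\mathcal T}|t|^{-m-1}I(t),$$
where, for large $w$,
$$I(t)=\iint\phi(x_S)\,\Omega\bigl(\kappa_0\log|t|-\mathcal L+h_S(x_S)+h\bigr)\,d\mu_{t,S}(x_S)\,d(\zeta_t^S*\sigma_t'^S)(h).$$
Here $h_S=\sum_{v\in S}h_v$, and products of measures on $\mathbf R$ are convolutions. Only $|t|\le B$ can contribute.

By (7), the convolution of all the $\zeta_{t,p}$ gives mass $O((\log x(t))^C\mathcal L^{b-1})$ to each unit interval in $[0,C\mathcal L]$. Hence
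$$I(t)\ll\Xi(t)\Psi(t)\mathcal L^{b-1}.\tag{11}$$

Put $g(y)=y^{b-1}/((b-1)!\prod\kappa_\alpha)$ for $y>0$, and $g(y)=0$ otherwise. Write $y(t,\mathbf a)=\mathcal L-\kappa_0\log|t|-\kappa(\mathbf a)$. We compare $I(t)$ with
$$I^*(t)=\delta_w^{\,b}\int\phi\,d\mu_{t,S}\ {\sum_{\mathbf a}}'g(y(t,\mathbf a)).$$
This also satisfies (11), uniformly in $w$, since $\delta_w^b\prod_{p\le w}\|\zeta_{t,p}\|\ll(\log x(t))^C$.

By (11), Lemma 4.3 and Cauchy's inequality, any set of $t$ with small $\mathbf P_T$-measure contributes little to either normalized sum. So does the range $|t|\le B^\varepsilon$. We choose first $\varepsilon$ and a large compact subset of $V(\mathbf R)$, then $w$, then a large compact subset of $\prod_{p\le w}V(\mathbf Q_p)$, and finally we let $B\to\infty$. We may thus assume that $t$ lies in these compact sets, and that
$$|t|>B^\varepsilon,\qquad x(t)\le w,\qquad\sum_{p>w}\epsilon_p(t)\le\varepsilon.$$

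Then $\|\sigma_t'^S-\gamma_t^S\|\ll\varepsilon\|\gamma_t^S\|$. Replacing $\sigma_t'^S$ by $\gamma_t^S$ therefore changes $I(t)$ by $O(\varepsilon)$ times the bound (11), and turns $I(t)$ into a sum over $\mathbf a$. Each term of this sum, and of $I^*(t)$, is $O(\Xi_S(t)\Psi(t)\mathcal L^{b-1})$, where $\Xi_S=\prod_{p\le w}\|\gamma_{t,p}\|$. There are three ranges.

- **$y(t,\mathbf a)<-\varepsilon\mathcal L$.** Both terms vanish for large $B$.

- **$|y(t,\mathbf a)|\le\varepsilon\mathcal L$.** This is a slab of volume $O(\varepsilon)$ in $\Lambda\cap\{\theta\le1\}$. Apply Proposition 3.4 with $\varphi_f$ a truncation of $\Xi_S$, and then Cauchy's inequality. The total contribution is $O(\varepsilon^{1/2})$ for large $w$.

- **$y(t,\mathbf a)>\varepsilon\mathcal L$.** Since $x(t)\le w$, partial summation in (8) shows that the residue of $\zeta^S_{K_{\alpha,t}}$ is $\delta_w(1+O(1/\log w))$. Apply (6) to the ideals whose norm exceeds an arbitrarily small power of $B$, and (7) to the others. Uniformly for $\varepsilon\mathcal L/2\le y\ll\mathcal L$, we get
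$$\int\Omega(h-y)\,d\zeta_t^S(h)=\delta_w^{\,b}\bigl(1+O(1/\log w)\bigr)g(y)+o(\mathcal L^{b-1}).$$
The laws of $h_S$ are tight on our compact sets. So the corresponding terms of $I(t)$ and $I^*(t)$ agree with this accuracy.

It remains to sum $I^*(t)$. We apply Proposition 3.4 to truncations of $\varphi(t)=\int\phi\,d\mu_{t,S}$ and of $\chi=g(1-\kappa_0\theta-\sum\kappa_{ij}u_{ij})$. By Fubini's theorem and (1), the limit is
$$\int\phi\,d\tau\cdot\int_\Lambda g\Bigl(1-\kappa_0\theta-\sum\kappa_{ij}u_{ij}\Bigr)\,d\theta\,du.$$

By Proposition 1.2, the dual of the effective cone is $\Lambda\times\mathbf R_+^b$. The second integral is the density at $1$ of the image of Lebesgue measure on this cone under $-K_X$. This density is homogeneous of degree $\rho-1$, so its value at $1$ is $\alpha(X)/(\rho-1)!$. This proves Theorem 2.2, and with it Theorem 1. ∎

## 5. Blow-ups

### 5.1. Proof of Corollary 2

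Let $L_1,\dots,L_e$ define the given fibres. The group $\mathbf G_a^n$ acts on $P$ by $y\mapsto y+L_1(t)\cdots L_e(t)\,a$. It fixes these fibres pointwise, so the action lifts to $X$. All fibres of $X\to\mathbf P^1$ are reduced with normal crossings, and their components are geometrically irreducible. The boundary of the general orbit is a hyperplane, so $\mathcal T=V(\mathbf Q)$ and $\mathcal R=X^\circ(\mathbf Q)$. ∎

If three of the fibres contain a centre, then $\operatorname{Aut}^0(X)$ preserves every fibre. So no connected group acts on $X$ with an open orbit. The construction also works over $\mathbf P^m$, with disjoint sections over $e$ rational hyperplanes as centres.

### 5.2. Families of blow-ups of $\mathbf P^2$

Let $X$ be the blow-up of $\mathbf P^m\times\mathbf P^2$ along a smooth geometrically irreducible subvariety $x_0=f(t;x_1,x_2)=0$ which dominates $\mathbf P^m$. The general fibres are forms of the surfaces of [CT1]. Near a singular point, a fibre has equation $x_0u=f_t$. It has singularities of type $A$ if $f_t\ne0$, and normal crossings if $f_t=0$, which happens in codimension at least two. Theorem 1 gives $N(\mathcal R,B)\sim cB(\log B)^2$.

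Take $m=1$ and $f=t_0f_0+t_1f_1$, where $f_0/f_1$ is a cyclic cubic cover of $\mathbf P^1$ over $\mathbf Q$. Infinitely many fibres are then blow-ups in three rational collinear points. By [CT1], each has $\gg B(\log B)^3$ points. So the thin set in Theorem 1 cannot in general be replaced by a proper closed subset.

**Remarks 5.3.**

1°) Section 2 uses (b) and (c) only through the description of the height and Theorem 2.2. Its method reduces counting on other unipotent families to a weighted sum over the base. Reducible fibres over a point of high degree lead to divisor sums over binary forms of high degree, and multiple fibres lead to powerful values of linear forms. We cannot evaluate these sums.

2°) The proof gives no error term, and hence no continuation of the height zeta function. It also says nothing about blow-ups of the plane in many points in general position, which carry no action of a connected group.
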